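# Closed characteristics in cotangent bundles: almost existence and Weinstein's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be a closed manifold that is not aspherical. We prove that every bounded open subset of $T^*Q$ has finite $\pi_1$-sensitive Hofer–Zehnder capacity, also in the presence of a magnetic field. This proves the almost existence conjecture of Barraud, Damian, Humilière and Oancea. For an arbitrary closed $Q$, we prove that a closed hypersurface of restricted contact type in $T^*Q$ carries either a contractible closed Reeb orbit or one in every nontrivial free homotopy class. In particular, Weinstein's conjecture in its original form holds in the cotangent bundle of every closed manifold.

## 1. Introduction

Throughout, $Q$ is a closed connected manifold of dimension $n\ge2$, and $\lambda=p\,dq$ is the Liouville form of $\pi:T^*Q\to Q$. For a closed 2-form $\sigma$ on $Q$, put $\omega_\sigma=d\lambda+\pi^*\sigma$. Homotopy classes of orbits are always taken in $T^*Q$.

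For an open set $V\subset T^*Q$, the *$\pi_1$-sensitive Hofer–Zehnder capacity* $c^\circ_{HZ}(V)$ is the supremum of $\max H$ over all $H\in C_c^\infty(V)$ such that:

- $H\ge0$, and $H=\max H$ on a nonempty open set;
- $H$ has no nonconstant contractible periodic orbit of period at most $1$.

### Previous results

Weinstein [W] conjectured that a closed hypersurface $\Sigma$ of contact type with $H^1(\Sigma;\mathbb R)=0$ carries a closed characteristic. In $T^*Q$, Hofer and Viterbo [HV] proved existence for contact type hypersurfaces enclosing the zero section. Viterbo [V] removed the enclosing condition for simply connected $Q$.

Finiteness of the capacity gives orbits on almost every energy level. It was proved in the following cases.

- The Hurewicz map $\pi_2(Q)\to H_2(Q)$ is nonzero and $\sigma=0$ (Albers–Frauenfelder–Oancea [AFO]).
- $Q$ is rationally inessential and $\sigma=0$ (Frauenfelder–Pajitnov [FP]).
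- $Q$ is orientable and $\sigma$ does not vanish on $\pi_2(Q)$ (Groman–Merry [GM, Theorem 1.3]).

Irie [I] proved finiteness of the ordinary capacity when $Q$ has a circle action with noncontractible orbits. For Tonelli Hamiltonians over non-aspherical manifolds, almost existence is due to Asselle and Benedetti [AB].

Barraud and Cornea [BC] introduced coefficients in the chains of a based loop space in order to extract information from higher-dimensional Floer moduli spaces. Barraud, Damian, Humilière and Oancea developed this method for periodic orbits. They stated the following as their "ultimate goal".

**Conjecture** [BDHO, Conjecture 1.2]. *If $Q$ is not a $K(\pi,1)$, then every closed hypersurface in $T^*Q$ has the almost existence property for contractible closed characteristics.*

They prove it under topological conditions on the hypersurface or on $Q$. They also point out that no known technique bounds the capacity for manifolds such as $T^9\#(S^3\times S^6)$.

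### New results

**Theorem A.** *Suppose that $Q$ is not aspherical, and let $\sigma$ be a closed 2-form on $Q$. Then every bounded open subset $V$ of $(T^*Q,\omega_\sigma)$ satisfies $c^\circ_{HZ}(V)<\infty$.*

The new case is $\sigma|_{\pi_2(Q)}=0$, which includes the standard symplectic form.

Recall the almost existence theorem ([HZ, Chapter 4], [MS]; see also [FP] and [BDHO, §6]). If a compact regular level has a neighbourhood of finite $c^\circ_{HZ}$, then almost every nearby level carries a contractible periodic orbit. Theorem A therefore gives the following.

**Corollary 1.** *The conjecture above is true. More generally, if $Q$ is not aspherical, almost every nonempty regular level of any proper smooth function on $(T^*Q,\omega_\sigma)$ carries a contractible periodic orbit. Every closed hypersurface of contact type carries a contractible closed characteristic.*

The hypothesis on $Q$ cannot be dropped, since a nonpositively curved manifold has no contractible closed geodesic.

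The second theorem has no hypothesis on $Q$. A hypersurface has *restricted contact type* if some globally defined primitive of $d\lambda$ restricts to a contact form on it.

**Theorem B.** *Let $\Sigma\subset (T^*Q,d\lambda)$ be a closed connected hypersurface of restricted contact type. Then $\Sigma$ carries a contractible closed Reeb orbit, or it carries a closed Reeb orbit (possibly multiply covered) in every nontrivial free homotopy class.*

If $\Sigma$ has contact type and $H^1(\Sigma;\mathbb R)=0$, its contact form differs from $\lambda|_\Sigma$ by an exact form. So it has restricted contact type.

**Corollary 2.** *Weinstein's conjecture, as stated in [W], holds in the cotangent bundle of every closed manifold.*

For aspherical $Q$ we do not treat contact type hypersurfaces that are not of restricted contact type. Nor do we decide whether the ordinary Hofer–Zehnder capacity is finite; see [OP] for that problem. The preprint arXiv:2412.20731 announces the Weinstein conjecture for all contact manifolds. Later literature treats that conjecture as open, and it would imply neither Theorem A nor the homotopical conclusion of Theorem B.

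### Method

The strategy of killing the class of the constant loops with twisted coefficients comes from [AFO] and [BDHO]. The new ingredient for Theorem A is a coefficient system that does this for every non-aspherical $Q$ (§2). It is either a localization of $C_*(\Omega^2Q)$ or its linear dual. We combine it with a linking argument in the spirit of [HV, HZ], applied to a discrete action functional of the kind used by Chaperon [Cha] and Kragh [Kr].

For Theorem B we use a version of the Chiu–Tamarkin projector [Chi, Z]. Over an aspherical base, the resulting invariant is the same for every free homotopy class, including the trivial one. Neither proof uses holomorphic curves.

**Notation.** We fix a Riemannian metric on $Q$. The universal cover is $M$ and its deck group is $\Gamma$. Functions and flows are lifted to $T^*M$ without change of notation.

## 2. A coefficient system that kills the constant loops

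Let $k$ be a field. A *local system* on a space $B$ means a functor from its fundamental $\infty$-groupoid to the derived $\infty$-category of $k$. For connected $B$ this is a dg module over $C_*(\Omega B;k)$, as in [BDHO]. Gradings in this section are homological.

A pullback functor $f^*$ has a left adjoint $f_!$ and a right adjoint $f_*$. They are given by chains and cochains on the homotopy fibres, and both satisfy base change for homotopy pullback squares. For connected $B$, the bar construction gives a spectral sequence
$$\operatorname{Tor}^{H_*(\Omega B)}\bigl(k,H_*(\mathcal M_b)\bigr)\Longrightarrow H_*(B;\mathcal M).\tag{2.1}$$
It converges for unbounded $\mathcal M$, because the bar filtration is exhaustive and bounded below.

Let $\mathcal L$ be the space of contractible free loops in $Q$. Let $e:\mathcal L\to Q$ be evaluation, and $i:Q\to\mathcal L$ the inclusion of the constant loops. Fix $q\in Q$, and let $j:Y=\Omega_0Q\to\mathcal L$ be the inclusion of the fibre of $e$ over $q$. Since $ei=\mathrm{id}$, there is a natural map $i^*\mathcal F=e_!i_!i^*\mathcal F\to e_!\mathcal F$. Its stalk at $q$ is the map $\mathcal F_q\to C_*(Y;j^*\mathcal F)$ induced by the base point of $Y$.

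**Theorem 2.1.** *If $Q$ is not aspherical, there are a field $k$, a local system $\mathcal F$ on $\mathcal L$ and a morphism $u:k_Q\to i^*\mathcal F$ such that:*

*(a) $u_q(1)\neq0$ in $H_0(\mathcal F_q)$;*

*(b) the composite $k_Q\to i^*\mathcal F\to e_!\mathcal F$ is zero.*

**Proof.** The connected H-space $Y$ is not weakly contractible. By the Hurewicz theorem and universal coefficients, $\widetilde H_*(Y;k)\ne0$ for some prime field $k$. Fix such a field and put
$$A=C_*(\Omega Y;k),\qquad R=H_*(A),\qquad \Pi=\pi_1(Y)=\pi_2(Q).$$
The algebra $R$ is graded commutative, and $R=k[\Pi]\otimes R'$ with $R'=H_*(\Omega_0Y;k)$. Let $\mathfrak m$ be the kernel of the augmentation $\operatorname{aug}:R\to k$.

The connected Hopf algebra $R'$ is the directed union of its finitely generated Hopf subalgebras $R'_\alpha$. We use two classical facts [MM, Theorems 4.4 and 7.11].

- $R'$ is free over each $R'_\alpha$.
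- As an algebra, $R'_\alpha$ is the tensor product of a polynomial algebra and finitely many algebras $k[x]/(x^r)$ (Borel's theorem).

In particular, the quotient $R'/\mathrm{nil}$ by the ideal of nilpotent elements is a domain.

The homotopy pullback of $i$ and $j$ is a point. Base change therefore gives isomorphisms of $A$-modules
$$j^*i_!k\simeq A,\qquad j^*i_*k\simeq \operatorname{Hom}_k(A,k).\tag{2.2}$$

*Case 1: $\Pi$ has an element of infinite order, or $R'$ has a non-nilpotent homogeneous element of positive degree.*

Let $\mathcal S\subset R$ be the set of homogeneous elements with nonzero image in the domain
$$k[\Pi/\mathrm{torsion}]\otimes R'/\mathrm{nil}.$$
This set is multiplicative, does not contain $0$, and is preserved by all self-homotopy equivalences of $Y$. It also meets $\mathfrak m$: take $g-1$ with $g$ of infinite order, or the non-nilpotent element.

For $s\in\mathcal S$, let $A/s$ be the cone of the module map $A[|s|]\to A$ defined by $s$. Let $\mathcal T$ be the subcategory of local systems on $\mathcal L$ generated by the objects $j_!(A/s)$ under shifts and colimits. Bousfield localization gives a triangle
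$$\mathcal N\to i_!k\to\mathcal F,\qquad \mathcal N\in\mathcal T,\quad \mathcal F\in\mathcal T^\perp .$$
Let $u$ be adjoint to the second arrow.

By adjunction, every $s\in\mathcal S$ acts invertibly on $H_*(\mathcal F_q)$. An element of $\mathcal S\cap\mathfrak m$ thus acts both invertibly and by zero on $\operatorname{Tor}^R(k,H_*(\mathcal F_q))$. By (2.1), $e_!\mathcal F=0$. This proves (b).

Call an $A$-module *torsion* if each of its homogeneous homology classes is killed by an element of $\mathcal S$. Torsion modules are closed under shifts, cones and direct sums, hence under colimits. They are also closed under pullback by self-equivalences of $Y$. The module $A/s$ is torsion, since $s^2$ kills its homology.

The homotopy pullback $Y\times_{\mathcal L}Y$ is $Y\times\Omega Q$. Its projections send $(y,\gamma)$ to $y$ and to $c_\gamma(y)=\gamma^{-1}y\gamma$. Hence
$$j^*j_!(A/s)\simeq\operatorname*{colim}_{\gamma\in\Omega Q}c_\gamma^*(A/s)$$
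is torsion, and so $j^*\mathcal N$ is torsion. If $u_q(1)=0$, then by (2.2) the element $1\in R$ comes from $H_0(\mathcal N_q)$. It is then killed by some $s\in\mathcal S$, which is impossible. This proves (a).

*Case 2: $\Pi$ is a torsion group, and all homogeneous elements of positive degree in $R'$ are nilpotent.*

Put $\mathcal F=i_*k$, and let $u$ be the restriction to $Q$ of the unit $k_{\mathcal L}\to i_*k$. By (2.2), $H_*(\mathcal F_q)$ is the graded dual $R^\vee$, which lies in degrees $\le0$. Moreover $u_q(1)=\operatorname{aug}$. This proves (a).

In this case $R$ is a directed union of finite-dimensional algebras $R_\alpha=k[\Pi_\alpha]\otimes R'_\alpha$, with $\Pi_\alpha\subset\Pi$ finite, and it is free over each of them. Each $R_\alpha$ is a graded Frobenius algebra: $R_\alpha^\vee$ is a shift of $R_\alpha$. Writing $R\cong R_\alpha\otimes V_\alpha$, we see that $R^\vee\cong R_\alpha^\vee\otimes V_\alpha^\vee$ is free over $R_\alpha$. Passing to the union gives $\operatorname{Tor}^R_{>0}(k,R^\vee)=0$. By (2.1),
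$$H_*(Y;j^*\mathcal F)=R^\vee/\mathfrak mR^\vee .$$
Thus $e_!\mathcal F$ has homology only in degrees $\le0$. A morphism from $k_Q$ to such a local system is determined by its effect on $H_0$ of one stalk. It remains to show that $\operatorname{aug}\in\mathfrak mR^\vee$.

There is a homogeneous $x\in\mathfrak m$ whose annihilator lies in $\mathfrak m$. If $R'\ne k$, take any nonzero element of positive degree in $R'$. If $R'=k$, then $k$ has positive characteristic $p$ and $\Pi$ has an element $g$ of order $p$. Indeed, otherwise all $R_\alpha$ would be semisimple, and (2.1) would give $H_*(Y;k)=k$. Take $x=g-1$. Its annihilator is generated by $1+g+\dots+g^{p-1}\in\mathfrak m$.

The functional $xr\mapsto\operatorname{aug}(r)$ is therefore well defined on $xR$. Extend it to a homogeneous $\phi\in R^\vee$. Then $x\phi=\pm\operatorname{aug}$, which proves (b). ∎

We now put this result in geometric form. Fix $\varepsilon>0$ smaller than half the injectivity radius of $Q$. For $N\geq 2$, let
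$$\Lambda=\bigl\{(x_j)_{j\in\mathbb Z/N}\in M^N:\ \operatorname{dist}(x_j,x_{j+1})<\varepsilon\bigr\}/\Gamma .$$
This is the open subset of $Q^N$ consisting of contractible geodesic polygons with sides shorter than $\varepsilon$. It contains $Q$ as the constant polygons, with codimension $d=(N-1)n$. Let $\Lambda^\mu\subset\Lambda$ consist of the polygons whose sides all have length at most $\mu/N$.

**Proposition 2.2.** *Let $Q$ be oriented and not aspherical. There is $\mu>0$ such that, for every $N>\mu/\varepsilon$, no continuous map $w:D^d\to\Lambda$ has both of the following properties:*

1. *$w^{-1}(Q)=\{0\}$, and $w$ is smooth and transverse to $Q$ near $0$;*
2. *$w(\partial D^d)\cap\Lambda^\mu=\emptyset$.*

**Proof.** Take $\mathcal F$ and $u$ from Theorem 2.1, and put $c=u_*[Q]\in H_n(Q;i^*\mathcal F)$. By (b), $c$ maps to zero in $H_n(\mathcal L;\mathcal F)=H_n(Q;e_!\mathcal F)$.

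Any compact family of loops can be deformed into a family of broken geodesics, keeping constant loops fixed. Hence, for some $\mu$, the class $c$ already vanishes on the subspace $\mathcal L^\mu$ of $\mu$-Lipschitz loops.

Pull $\mathcal F$ back to $\Lambda$ by geodesic interpolation. Sampling at the times $j/N$ maps $\mathcal L^\mu$ to $\Lambda^\mu$. Sampling followed by interpolation is homotopic to the inclusion, relative to $Q$. So $c$ vanishes in $H_n(\Lambda^\mu;\mathcal F)$.

Suppose that $w$ exists. Then $c$ vanishes on the oriented manifold $O=\Lambda\setminus w(\partial D^d)$, which contains $\Lambda^\mu$. Poincaré duality holds for local systems, by the usual Mayer–Vietoris argument, and is natural for open inclusions. Consider
$$H_n(O;\mathcal F)\cong H^d_c(O;\mathcal F)\xrightarrow{\,w^*\,}H^d(D^d,\partial D^d;w^*\mathcal F)\cong H_0(\mathcal F_{w(0)}).$$
The last isomorphism holds because the disc is contractible. The dual of $c$ is the product of $u$ with the Thom class of $Q\subset O$. By property 1, the image of $c$ is $\pm u_{w(0)}(1)$. This is nonzero by (a), a contradiction. ∎

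## 3. A generating function for short times

Assume $\sigma|_{\pi_2(Q)}=0$. Then the lift of $\sigma$ to $M$ has a primitive $\theta$; take $\theta=0$ if $\sigma=0$. Put $\alpha=\lambda+\pi^*\theta$. The flow $\varphi^s$ of a Hamiltonian $F$ is defined by $\iota_{X_F}d\alpha=-dF$. The action of an orbit segment is
$$a_s(z)=\int_0^s\bigl(\alpha(X_F)-F\bigr)(\varphi^{s'}z)\,ds' .$$

For $\zeta=(x,\xi)\in T^*M$ and $\operatorname{dist}(x,y)<\varepsilon$, set
$$\Phi(\zeta,y)=\xi(\exp_x^{-1}y)+\int_{[x,y]}\theta ,$$
where $[x,y]$ is the short geodesic. Given $z=(x,p)$ and $z'=(y,p')$, there is a unique $\zeta=(x,\xi)$ with $p'+\theta_y=\partial_y\Phi(\zeta,y)$. Define
$$\kappa(z,z')=(\zeta,\beta),\qquad \beta=\partial_\zeta\Phi(\zeta,y)+\pi^*(p+\theta_x)\in T_\zeta^*(T^*M).$$
By construction,
$$d\Phi=\beta\,d\zeta+\alpha(z')-\alpha(z).\tag{3.1}$$
Adding an exact form to $\theta$ does not change $\kappa$, so $\kappa$ is $\Gamma$-equivariant. Also $\kappa(z,z)=(z,0)$.

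Split $\beta=(\beta^h,\beta^v)$ using the Levi-Civita connection. For small $\varepsilon$, which we now fix,
$$\beta^v=\exp_x^{-1}y,\qquad |\beta^h-p+\xi|\le\tfrac1{10}(1+|\xi|),\qquad \bigl||p'|-|\xi|\bigr|\le\tfrac1{10}(1+|\xi|).\tag{3.2}$$
Indeed, $\beta^h-p+\xi$ and $p'-\xi$ (after parallel transport) are affine in $\xi$. Their coefficients are smooth, $\Gamma$-invariant and zero at $y=x$.

The map $\kappa$ is injective: from $(\zeta,\beta)$ one recovers $y$, and then $p'$ and $p$.

**Lemma 3.1.** *Let $F$ be a smooth function on $T^*Q$. Assume that $F$ has compact support, or that $\sigma=0$ and $F=|p|$ outside a compact set. For small $|s|$ there are smooth families of diffeomorphisms $\zeta_s$ and functions $F_s$ on $T^*Q$, with $\zeta_0=\mathrm{id}$ and $F_0=0$, such that*
$$\kappa(z,\varphi^sz)=\bigl(\zeta_sz,\ dF_s(\zeta_sz)\bigr),$$
$$F_s(\zeta_sz)=\Phi(\zeta_sz,\pi\varphi^sz)-a_s(z),\qquad (\partial_sF_s)(\zeta_sz)=F(z).$$
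*At critical points of $F$, and for large $|p|$, one has $\zeta_sz=z$ and $F_s(z)=sF(z)$.*

**Proof.** Write $\kappa(z,\varphi^sz)=(\zeta_sz,\beta_s(z))$. At critical points of $F$ we have $\zeta_sz=z$. If $F=|p|$ at infinity, the Gauss lemma gives $\zeta_sz=z$ for large $|p|$. Hence $\zeta_s$ is a diffeomorphism for small $|s|$.

Define $F_s$ by the second formula. Its right side does not change when an exact form is added to $\theta$, so $F_s$ is $\Gamma$-invariant. On the space of pairs $(z,s)$, Cartan's formula gives
$$da=\alpha(\varphi^sz)-\alpha(z)-F(z)\,ds .$$
Subtracting this from (3.1) gives $d(\Phi-a)=\beta\,d\zeta+F(z)\,ds$. This proves the first and third formulas. The last assertion follows by integrating the third. ∎

## 4. Proof of Theorem A

A Hamiltonian on $T^*Q$ lifts to the cotangent bundle of the orientation cover, and nonconstant contractible orbits project to nonconstant contractible orbits. So we may assume that $Q$ is oriented. By the theorem of Groman and Merry quoted in §1, we may also assume $\sigma|_{\pi_2(Q)}=0$.

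Choose the metric so that $V\subset\{|p|<1\}$. Take $\mu$ from Proposition 2.2 and put
$$C=3\mu+\sup\Bigl\{\int_\ell\theta:\ \ell\text{ a loop in }M\text{ of length}\le\mu+1\Bigr\}.$$
This is finite, because $\int_\ell\theta$ is $\Gamma$-invariant and $\Gamma$ acts cocompactly.

Let $H\in C^\infty_c(V)$ be equal to its maximum $m$ on a nonempty open set, and assume $m>C$. We show that $H$ has a nonconstant contractible 1-periodic orbit. This gives $c^\circ_{HZ}(V)\le C$.

### The functional

Choose a smooth convex function $g:[0,\infty)\to[0,\infty)$ with $g=0$ on $[0,2]$ and $g'=\mu$ on $[3,\infty)$. Then
$$rg'(r)-g(r)\le\mu r-g(r)\le3\mu .$$
Apply Lemma 3.1 to $F=-H$, and set
$$G(x,\xi)=F_{1/N}(x,\xi)+g(|\xi|)/N .$$
Here $N$ is so large that the lemma applies, $\mu/N<\varepsilon/2$, and the fibre derivative satisfies $|d^vG|\le\varepsilon/2$. By the lemma, $F_{1/N}\ge-m/N$ everywhere, and $F_{1/N}=0$ for $|\xi|\ge1$.

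Let $\mathcal E\to\Lambda$ be the vector bundle of tuples $\zeta_j=(x_j,\xi_j)$, with $j\in\mathbb Z/N$ and $\xi_j\in T^*_{x_j}M$. Define
$$S:\mathcal E\to\mathbb R,\qquad S=\sum_j\bigl(\Phi(\zeta_j,x_{j+1})-G(\zeta_j)\bigr).$$
The preceding bounds give
$$S\le m\ \text{ on }\mathcal E|_Q,\qquad S\le m+C\ \text{ on }\mathcal E|_{\Lambda^\mu}.\tag{4.1}$$

Define $z_j=(x_j,p_j)$ by $p_j+\theta=\partial_y\Phi(\zeta_{j-1},x_j)$. Then $\kappa(z_j,z_{j+1})=(\zeta_j,\beta_j)$ for some $\beta_j$, and
$$dS=\sum_j\bigl(\beta_j-dG(\zeta_j)\bigr)\,d\zeta_j.\tag{4.2}$$

Give $\mathcal E$ the following complete Riemannian metric. Horizontally, it is the lift of a complete metric on $\Lambda$. Vertically, it is the fibre metric divided by $1+\sum_j|\xi_j|^2$. By (3.2) and (4.2),
$$\operatorname{dist}(x_j,x_{j+1})\le|d^vG(\zeta_j)|+\|dS\|.\tag{4.3}$$

The vector field $\Xi=\sum_j\xi_j\partial_{\xi_j}$ has length at most $1$. Where all $|\xi_j|\ge1$, we have
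$$S=dS(\Xi)+\frac1N\sum_j\bigl(|\xi_j|g'(|\xi_j|)-g(|\xi_j|)\bigr)+\sum_j\int_{[x_j,x_{j+1}]}\theta .$$
If also $\|dS\|\le1/N$, then by (4.3) the polygon has length at most $\mu+1$. Consequently
$$\min_j|\xi_j|\ge1\ \text{ and }\ \|dS\|\le1/N\quad\Longrightarrow\quad S\le C+\|dS\|.\tag{4.4}$$

### Step 1: the Palais–Smale condition holds on $\{S\ge m\}$

Take a sequence with $S\ge m$ and $\|dS\|\to0$. By (4.3), the polygons stay in a compact subset of $\Lambda$. The horizontal derivative of $G$ is bounded, so by (4.2) the $\beta_j^h$ are bounded. Then (3.2) gives
$$|\xi_j|\le2|\xi_{j-1}|+O(1)\qquad\text{for all }j\in\mathbb Z/N.$$
Since $m>C$, (4.4) shows that eventually at least one $|\xi_j|$ is less than $1$. Hence all $\xi_j$ are bounded, and a subsequence converges.

### Step 2: a critical point with $S>m$ gives the required orbit

Let $\mathbb B$ be the closed unit disc bundle. It is preserved by $\varphi^{1/N}$ and by $\zeta_{1/N}$, since both are the identity outside $\operatorname{supp}H$.

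Consider a critical point with $S>m$. Whenever $|\xi_j|\le2$, we have $\beta_j=dF_{1/N}(\zeta_j)$. Lemma 3.1 and the injectivity of $\kappa$ then give
$$z_{j+1}=\varphi^{1/N}z_j,\qquad \zeta_j=\zeta_{1/N}z_j .\tag{4.5}$$

By (4.4), some $\zeta_j$ lies in $\mathbb B$. Then $z_j,z_{j+1}\in\mathbb B$ by (4.5). If $|\xi_{j+1}|>2$, then $\beta^h_{j+1}=0$, and (3.2) gives $|p_{j+1}|>1$, a contradiction. So (4.5) applies to the index $j+1$, and $\zeta_{j+1}\in\mathbb B$.

By induction, (4.5) holds for all $j$. Thus $z_0$ lies on a 1-periodic orbit of $-H$ in $T^*M$. If this orbit were constant, Lemma 3.1 would give $S=H(z_0)\le m$. Reversing time and projecting to $T^*Q$, we obtain a nonconstant contractible 1-periodic orbit of $H$.

### Step 3: such a critical point exists

Choose $(x_*,p_*)$ in the interior of $\{H=m\}$, and coordinates on $M$ centred at $x_*$. Near $(x_*,p_*)$ we have $G=-m/N$. For small $\mathbf x=(x_1,\dots,x_{N-1})\in\mathbb R^d$ and a constant $L$, put
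$$x_0=x_N=0,\qquad \xi_j=p_*+L(x_{j+1}-x_j).$$
We have $\exp_{x_j}^{-1}x_{j+1}=x_{j+1}-x_j+O(|\mathbf x|^2)$, and the integral of $\theta$ around the polygon is $O(|\mathbf x|^2)$. Therefore
$$S=m+L\sum_j|x_{j+1}-x_j|^2+O(|\mathbf x|^2)+O(L|\mathbf x|^3),$$
with constants independent of $L$.

Fix $L$ large, and restrict $\mathbf x$ to a sufficiently small closed disc. This gives a $d$-disc in $\mathcal E$ on which $S>m$ except at the centre. Its projection to $\Lambda$ is transverse to $Q$ at the centre.

Suppose that $S$ has no critical value greater than $m$. By Step 1, the vector field $\nabla S/\|\nabla S\|^2$ is bounded on $S^{-1}(J)$ for each compact interval $J\subset(m,\infty)$. By completeness, its flow can be applied to the boundary of our disc for time $C+1$. Attach the resulting cylinder to the disc. We get a map $D^d\to\mathcal E$ with $S>m$ away from the centre and $S>m+C$ on the boundary.

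By (4.1), its projection to $\Lambda$ has both properties listed in Proposition 2.2. This contradiction proves Theorem A. ∎

## 5. Proof of Theorem B

By Corollary 1 we may assume that $Q$ is aspherical, so that $M$ is contractible. In this section $\sigma=0$ and $k=\mathbb F_2$.

### 5.1. The defining Hamiltonian

A global primitive of $d\lambda$ has the form $\lambda+\pi^*\vartheta+df$, with $\vartheta$ a closed 1-form on $Q$. After translating $\Sigma$ by $\vartheta$, we may assume that its contact form is the restriction of $\lambda'=\lambda+df$.

Since $H_{2n-1}(T^*Q;\mathbb F_2)=0$, the hypersurface $\Sigma$ bounds a compact domain $U$. Choose a smooth function $F$ with regular zero level $\Sigma$, with $U=\{F\le0\}$, and with $F=|p|$ for $|p|\ge r_0$.

The Liouville field of $\lambda'$ expands volume, so it points out of $U$. Thus $\lambda'(X_F)>0$ on $\Sigma$. Choose $c,\delta>0$ such that $dF\neq0$ and $\lambda'(X_F)-F\ge c$ on $\{|F|\le3\delta\}$. Since $f$ is bounded on this set, there is $C_0>0$ with
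$$a_s(z)\ge cs-C_0\qquad\text{whenever } s\ge0\text{ and }|F(z)|\le3\delta.\tag{5.1}$$
This is the only use of the contact hypothesis.

### 5.2. Facts about sheaves

All functors are derived. We write $SS$ for the microsupport and $\dot{SS}$ for its nonzero part. We use the standard estimates for proper direct images, noncharacteristic inverse images and noncharacteristic tensor products [KS, §5.4]. A complex with empty $\dot{SS}$ has locally constant cohomology sheaves; we call it *locally constant*. For the extension of this theory to unbounded complexes, see [RS].

We need three further facts.

**(F1)** [GKS, Proposition 3.12]. Let $P$ be a manifold. Let $h$ be smooth and homogeneous of degree one on $T^*P\setminus0$, with complete flow $\psi^s$. For a bounded complex $K_0$ on $P$, there is a locally bounded complex $K$ on $P\times\mathbb R$ with $K|_{s=0}\cong K_0$ and
$$\dot{SS}(K)\subset\{(\psi^s(v);\,s,-h(v)):v\in\dot{SS}(K_0),\ s\in\mathbb R\}.$$
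These conditions determine $K$ over any open interval containing $0$.

**(F2)** [T, Lemma 3.3], [GS, Theorem 1.16]. Let $\mathrm{pr}:P\times\mathbb R\to P$ be the projection. For each $v\in SS(\mathrm{pr}_!K)$ there are points $(v_i;s_i,\nu_i)\in SS(K)$ with $v_i\to v$ and $\nu_i\to0$. No properness is assumed.

**(F3)** A locally constant complex on a half-open interval, bounded or not, has zero compactly supported cohomology.

### 5.3. The kernel of the flow

Let $X=(M\times M)/\Gamma$, with diagonal $\Delta\cong Q$. Denote covectors at $([x,y],t)\in X\times\mathbb R$ by $(\xi,\eta,\tau)$, and let $\nu$ be dual to $s$. We apply (F1) on $X\times\mathbb R$ with
$$K_0=k_{\Delta\times(-\infty,0]}[-n],\qquad h=|\tau|\,F(y,\eta/|\tau|).$$

This function equals $|\eta|$ for $|\eta|\ge r_0|\tau|$, so it is smooth wherever $(\eta,\tau)\ne0$. Along orbits starting in $\dot{SS}(K_0)$ we have $|\xi|\le|\eta|+r_0|\tau|$. We may therefore multiply $h$ by a cutoff function of $|\xi|^2/(|\eta|^2+\tau^2)$, making it smooth off the zero section without changing those orbits. Its flow is complete, since it descends to the cotangent bundle of the closed manifold $Q\times Q\times S^1$.

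We obtain a complex $K$ on $X\times\mathbb R_t\times\mathbb R_s$. A nonzero covector $(\xi,\eta,\tau,\nu)$ of $SS(K)$ at $([x,y],t,s)$ has one of two forms.

- **(I)** It is $\rho\,(-p,p',-1,-F(z))$, where $\rho>0$, $z=(x,p)$, $(y,p')=\varphi^sz$ and $t=a_s(z)$.
- **(II)** It is $(-p,p',0,-|p|)$, where $p\ne0$, $t\le0$, and $(y,p')$ is the image of $(x,p)$ under the time $s$ flow of $|p|$.

Put $v_0=\sup|\partial_pF|$. On $\{\operatorname{dist}(x,y)>v_0|s|\}$, the complex $K$ is locally constant and vanishes at $s=0$. Hence
$$\operatorname{supp}K\subset\{\operatorname{dist}(x,y)\le v_0|s|\}.\tag{5.2}$$

**Lemma 5.1.** *For small $|s|$, the complex $K$ is isomorphic to $\mathrm{pr}_!k_Z$, where*
$$Z=\{(\zeta,y,t,s):\ \operatorname{dist}(\pi\zeta,y)<\varepsilon,\ \ t\le\Phi(\zeta,y)-F_s(\zeta)\}/\Gamma$$
*and $\mathrm{pr}$ forgets the fibre coordinate of $\zeta=(x,\xi)$.*

**Proof.** We verify the conditions of (F1), first over $\{\operatorname{dist}(x,y)<\varepsilon\}$.

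At $s=0$, the fibres of $Z$ over points with $x\ne y$ are closed half-spaces. These have zero compactly supported cohomology. The rest of $Z|_{s=0}$ is a rank $n$ vector bundle over $\Delta\times(-\infty,0]$. So the restriction to $s=0$ is $K_0$.

To make $\mathrm{pr}$ proper, compactify its fibres radially, writing $\xi=\hat\xi/r$ with $|\hat\xi|=1$. At finite points, $\dot{SS}(k_Z)$ consists of positive multiples of $d(\Phi-F_s-t)$ along $\{t=\Phi-F_s\}$. By (3.1) and Lemma 3.1, those that vanish on the fibre directions are of type (I).

Near $r=0$ we have $F_s=s|\xi|$, so
$$Z=\{\chi\ge0\}\cap\{r>0\},\qquad \chi=\hat\xi(\exp_x^{-1}y)-s-rt .$$
The hypersurfaces $\chi=0$ and $r=0$ are transverse. Over $r=0$, the microsupport therefore consists of covectors $\rho\,d\chi-\rho'dr$ with $\rho,\rho'\ge0$ and $\rho\chi=0$. If such a covector is nonzero and vanishes on the fibre directions, then
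$$\rho>0,\qquad \exp_x^{-1}y=s\hat\xi^\sharp,\qquad \rho t=-\rho'\le0 .$$
By the Gauss lemma it is of type (II).

As in (5.2), for small $|s|$ the direct image vanishes where $\operatorname{dist}(x,y)>\varepsilon/2$. Extension by zero thus adds no microsupport, and uniqueness in (F1) applies. ∎

Fix $t_0<-C_0$. For $\gamma\in\Gamma$, define $f_\gamma:M\to X$ by $f_\gamma(x)=[x,\gamma x]$. We use the same symbol for its product with $\mathrm{id}_{\mathbb R^2}$. Put
$$\mathbb H_\gamma=H^*_c\bigl(M\times[t_0,\infty)_t\times(0,\infty)_s;\ f_\gamma^{-1}K\bigr).$$
We prove the following three statements.

**(i)** The isomorphism type of $\mathbb H_\gamma$ does not depend on $\gamma$.

**(ii)** If $\gamma\neq1$ and $\Sigma$ has no closed Reeb orbit in the class of $\gamma$, then $\mathbb H_\gamma=0$.

**(iii)** If $\Sigma$ has no contractible closed Reeb orbit, then $\mathbb H_1\ne0$.

Together they imply Theorem B.

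### 5.4. Proof of (i)

Let $E=\mathrm{pr}_!(K\otimes k_{\{s>0\}})$, a complex on $X\times\mathbb R_t$. The tensor product is noncharacteristic. Its covectors have the form $(\xi,\eta,\tau,\nu-\rho')$, where $(\xi,\eta,\tau,\nu)\in SS(K)$, $s\ge0$, $\rho'\ge0$ and $s\rho'=0$.

Choose $C_1>0$ with $F\ge|p|-C_1$. Covectors of both types (I) and (II) satisfy
$$\nu\le C_1|\tau|-|\eta|,\qquad |\xi|\le|\eta|+r_0|\tau| .$$
For a sequence as in (F2), we have $\nu_i-\rho_i'\to0$, and hence $\liminf\nu_i\ge0$. It follows that, for some constant $C_2$,
$$SS(E)\subset\{|\xi|+|\eta|\le C_2|\tau|\}.\tag{5.3}$$

In particular, a nonzero covector of $SS(E)$ arises from covectors of type (I) with $\rho_i\to\rho>0$. If $s_i=0$ infinitely often, it lies over $t=0$. Otherwise $F(z_i)\to0$, and by (5.1) it lies over $t\ge-C_0$. So $E$ is locally constant near $t=t_0$.

Consequently $E\otimes k_{\{t\ge t_0\}}$ also satisfies (5.3). By (F2), its direct image $B$ on $X$, taken with proper supports, has empty $\dot{SS}$. Thus $B$ is locally constant. Let $B_0$ be its stalk.

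Base change and the contractibility of $M$ give
$$\mathbb H_\gamma\cong H_c^*(M;f_\gamma^{-1}B)\cong H^{*-n}(B_0).$$
The right side does not depend on $\gamma$. ∎

### 5.5. Proof of (ii)

Let $T_\gamma=\mathrm{pr}_!f_\gamma^{-1}K$, a complex on $\mathbb R_t\times\mathbb R_s$.

The map $f_\gamma$ factors through a closed embedding $M/\Gamma_\gamma\to X$, where $\Gamma_\gamma$ is the centralizer of $\gamma$. By the projection formula, $T_\gamma$ can be computed on $M/\Gamma_\gamma$ after tensoring with a locally constant sheaf. The pullback is noncharacteristic, since covectors of types (I) and (II) have $(\tau,\nu)\ne0$. The direct image from $(M/\Gamma_\gamma)\times\mathbb R^2$ is proper on the support, by (5.2).

Hence every nonzero covector of $SS(T_\gamma)$ has one of two forms.

- It is $\rho(-1,-F(z))$ at the point $(a_s(z),s)$, where $\rho>0$ and $\varphi^sz=\gamma z$.
- It is $(0,\nu)$ with $\nu<0$, at a point where $|s|$ is zero or the length of a closed geodesic.

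We use the following compactness statement.

**(∗)** *Suppose $\varphi^{s_i}z_i=\gamma z_i$, with $s_i\ge0$, $F(z_i)\to0$ and $a_{s_i}(z_i)\to t$. If $\Sigma$ has no closed Reeb orbit in the class of $\gamma$, then $s_i\to0$, $\gamma=1$ and $t=0$.*

Indeed, the periods $s_i$ are bounded by (5.1). Along a subsequence on which they had a positive limit, the projected orbits would subconverge to a closed orbit on $\Sigma$ in the class of $\gamma$. So $s_i\to0$, and the other assertions follow.

Put $E_\gamma=\mathrm{pr}_!(T_\gamma\otimes k_{\{s>0\}})$, a complex on $\mathbb R_t$. The tensor product is noncharacteristic, because $SS(T_\gamma)$ contains no covector $(0,\nu)$ with $\nu>0$. By (F2), a nonzero covector of $SS(E_\gamma)$ comes from a sequence with $s_i=0$ or from a sequence as in (∗). In the first case too, $\gamma=1$ and $t=0$.

Under the hypothesis of (ii), $E_\gamma$ is therefore locally constant. By (F3),
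$$\mathbb H_\gamma=H^*_c([t_0,\infty);E_\gamma)=0.\qquad∎$$

### 5.6. Proof of (iii)

By the argument just given, $E_1$ is locally constant away from $t=0$.

The functions $F_s/s$ converge smoothly to $F$ as $s\to0$, and equal $F$ outside a fixed compact set. So we can choose $s_1>0$ such that, with $b=\delta s_1$:

- $s_1$ is less than the injectivity radius of $Q$, and $t_0<-b$;
- Lemmas 3.1 and 5.1 apply on $[0,s_1]$;
- $|\partial_sF_s-F|<\delta/3$, and hence $|F_s/s-F|<\delta/3$, for $0<s\le s_1$;
- $F_{s_1}$ has no critical value in $[-2b,2b]$.

**Removing large times.** Let $E'=\mathrm{pr}_!(T_1\otimes k_{\{s\ge s_1\}})$. The tensor product is noncharacteristic, since $s_1$ is not the length of a closed geodesic. It adds nonnegative multiples of $ds$ along $s=s_1$.

By (F2) and (∗), a nonzero covector of $SS(E')$ over $t$ must come from fixed points $z_i$ of $\varphi^{s_1}$ with $\liminf F(z_i)\ge0$ and $a_{s_1}(z_i)\to t$. By Lemma 3.1, the $z_i$ are critical points of $F_{s_1}$, and $a_{s_1}(z_i)=-F_{s_1}(z_i)$. For large $i$ we have $F_{s_1}(z_i)>-b$, which forces $F_{s_1}(z_i)>2b$. So $E'$ is locally constant on $t>-2b$.

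Apply (F3) to $E_1$ on $[t_0,-b)$, and to $E'$ on $[-b,\infty)$. This gives
$$\mathbb H_1\cong H_c^*\bigl([-b,\infty)\times(0,s_1);\,T_1\bigr).$$

**Computing for small times.** By Lemma 5.1, the last group is the compactly supported cohomology of
$$\{(\zeta,t,s)\in T^*M\times\mathbb R\times(0,s_1):\ -b\le t\le-F_s(\zeta)\}.$$
The nonempty fibres in the $t$-direction are compact intervals. Hence $\mathbb H_1\cong H_c^*(W)$, where
$$W=\{(\zeta,s):\ 0<s<s_1,\ F_s(\zeta)\le b\}.$$

If $F_s(\zeta)\ge b$ for some $s\in(0,s_1]$, then $F(\zeta)>2\delta/3$, so $s\mapsto F_s(\zeta)$ is strictly increasing on $[0,s_1]$. Therefore the fibre of $W$ over $\zeta$ is $(0,s_1)$ if $F_{s_1}(\zeta)\le b$, and is a half-open interval otherwise. By (F3),
$$\mathbb H_1\cong H_c^{*-1}(\widetilde{U'}),$$
where $\widetilde{U'}\subset T^*M$ is the preimage of $U'=\{F_{s_1}\le b\}\subset T^*Q$.

The set $U'$ is a compact manifold with boundary, and it contains $U$. Triangulate it. The compactly supported simplicial cochains of $\widetilde{U'}$ form a bounded complex of free $k[\Gamma]$-modules. Its coinvariants are the cochains of $U'$. If this complex were acyclic, it would be contractible, and we would get $H^*(U';k)=0$. This is impossible, since $U'$ is nonempty.

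Hence $\mathbb H_1\ne0$. This proves (iii), and with it Theorem B. ∎

## References

- **[AB]** L. Asselle, G. Benedetti, *The Lusternik–Fet theorem for autonomous Tonelli Hamiltonian systems on twisted cotangent bundles*, J. Topol. Anal. 8 (2016).
- **[AFO]** P. Albers, U. Frauenfelder, A. Oancea, *Local systems on the free loop space and finiteness of the Hofer–Zehnder capacity*, Math. Ann. 367 (2017).
- **[BC]** J.-F. Barraud, O. Cornea, *Lagrangian intersections and the Serre spectral sequence*, Ann. of Math. 166 (2007).
- **[BDHO]** J.-F. Barraud, M. Damian, V. Humilière, A. Oancea, *Floer homology with DG coefficients. Applications to cotangent bundles*, arXiv:2404.07953.
- **[Cha]** M. Chaperon, *Une idée du type « géodésiques brisées » pour les systèmes hamiltoniens*, C. R. Acad. Sci. Paris 298 (1984).
- **[Chi]** S.-F. Chiu, *Nonsqueezing property of contact balls*, Duke Math. J. 166 (2017).
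- **[FP]** U. Frauenfelder, A. Pajitnov, *Finiteness of $\pi_1$-sensitive Hofer–Zehnder capacity and equivariant loop space homology*, J. Fixed Point Theory Appl. 19 (2017).
- **[GKS]** S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).
- **[GM]** Y. Groman, W. J. Merry, *The symplectic cohomology of magnetic cotangent bundles*, Comment. Math. Helv. 98 (2023); arXiv:1809.01085.
- **[GS]** S. Guillermou, P. Schapira, *Microlocal theory of sheaves and Tamarkin's non displaceability theorem*, in *Homological Mirror Symmetry and Tropical Geometry*, Springer, 2014; arXiv:1106.1576 (numbering as on arXiv).
- **[HV]** H. Hofer, C. Viterbo, *The Weinstein conjecture in cotangent bundles and related results*, Ann. Scuola Norm. Sup. Pisa 15 (1988).
- **[HZ]** H. Hofer, E. Zehnder, *Symplectic Invariants and Hamiltonian Dynamics*, Birkhäuser, 1994.
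- **[I]** K. Irie, *Hofer–Zehnder capacity of unit disk cotangent bundles and the loop product*, J. Eur. Math. Soc. 16 (2014).
- **[Kr]** T. Kragh, *The Viterbo transfer as a map of spectra*, J. Symplectic Geom. 16 (2018).
- **[KS]** M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- **[MM]** J. Milnor, J. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965).
- **[MS]** L. Macarini, F. Schlenk, *A refinement of the Hofer–Zehnder theorem on the existence of closed characteristics near a hypersurface*, Bull. London Math. Soc. 37 (2005).
- **[OP]** *Open problems in billiards and quantitative symplectic geometry*, arXiv:2602.12896, contribution of J. Bimmermann.
- **[RS]** M. Robalo, P. Schapira, *A lemma for microlocal sheaf theory in the $\infty$-categorical setting*, Publ. Res. Inst. Math. Sci. 54 (2018).
- **[T]** D. Tamarkin, *Microlocal condition for non-displaceability*, in *Algebraic and Analytic Microlocal Analysis*, Springer, 2018; arXiv:0809.1584.
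- **[V]** C. Viterbo, *Functors and computations in Floer homology with applications, I*, Geom. Funct. Anal. 9 (1999).
- **[W]** A. Weinstein, *On the hypotheses of Rabinowitz' periodic orbit theorems*, J. Differential Equations 33 (1979).
- **[Z]** B. Zhang, *Idempotence of microlocal kernels and $S^1$-equivariant Chiu–Tamarkin invariant*, arXiv:2306.12316.
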